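\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{enumitem}
\usepackage{url}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pr}{pr}

\title[Two conjugacy classes and finiteness properties]{Groups with two conjugacy classes and prescribed homological finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}
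\subjclass[2020]{Primary 20E32; Secondary 20E45, 20F06, 20J05}
\keywords{Simple groups, finiteness properties, conjugacy classes}

\begin{document}
\begin{abstract}
We prove that every countable torsion-free group embeds in a group of type $\FP_\infty$ with exactly two conjugacy classes, and that every countable group embeds in a simple group of type $\FP_\infty$ whose elements of infinite order are all conjugate. This gives a strong positive answer to a question of Llosa Isenrich, Schesler and Wu. More generally, every finitely generated group $H$ embeds in a simple group with this conjugacy property that has the same homological finiteness properties as $H$ over every ring and has cohomological dimension $\max\{2,\cd H\}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $R\neq 0$ be a commutative unital ring. A group $G$ has type $\FP_n(R)$ if $R$ has a projective resolution over $RG$ whose terms in degrees at most $n$ are finitely generated. It has type $\FP(R)$ if there is a finite resolution by finitely generated projective modules. We omit $R$ when $R=\Z$. Type $\FP_1$ is finite generation, while type $\FP_2$ is strictly weaker than finite presentability by the work of Bestvina and Brady~\cite{BB}. The difference is very visible on subgroups: Leary~\cite{LearySub} embedded every countable group in a group of type $\FP_2$, and Bartholdi and Mikhailov~\cite{BM}, using an argument from~\cite{OAIuniv}, recently improved this to type $\FP_\infty$.

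It is natural to ask whether such finiteness is compatible with simplicity. The strongest form of simplicity is to have only two conjugacy classes. Higman, Neumann and Neumann~\cite{HNN} embedded every countable torsion-free group in a countable group with this property. Some sixty years later Osin~\cite{Osin} showed that the overgroup can be finitely generated, that is, of type $\FP_1$. Our first result extends Osin's theorem to all degrees.

\begin{theorem}\label{intro:embedding}
Every countable torsion-free group embeds in a group of type $\FP_\infty$ with exactly two conjugacy classes. Every countable group embeds in a simple group of type $\FP_\infty$ in which all elements of infinite order are conjugate.
\end{theorem}

In particular, the following question \cite[Question 1.12]{LSW} has a positive answer.

\begin{question}[Llosa Isenrich--Schesler--Wu]\label{q:LSW}
Is every countable group a subgroup of a simple group of type $\FP_2$?
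\end{question}

Skipper, Witzel and Zaremsky~\cite{SWZ} showed that simple groups distinguish the homotopical finiteness properties $\F_n$. Llosa Isenrich, Schesler and Wu~\cite{LSW} then realized the finiteness properties of every Bestvina--Brady group by a simple group. On the homological side, two conjugacy classes are enough for this.

\begin{corollary}\label{intro:BB}
For every finite connected flag complex $L$ there is an infinitely presented group $G_L$ with exactly two conjugacy classes such that, for all $R$ and $n$,
\begin{enumerate}
\item $G_L$ is of type $\FP_n(R)$ if and only if $\widetilde H_i(L;R)=0$ for all $i<n$;
\item $G_L$ is of type $\FP(R)$ if and only if $\widetilde H_i(L;R)=0$ for all $i$.
\end{enumerate}
\end{corollary}

Both statements will be deduced from the following result.

\begin{theorem}\label{intro:main}
Every finitely generated group $H$ is a subgroup of a finitely generated, infinitely presented simple group $G$ with the following properties:
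\begin{enumerate}
\item all elements of infinite order in $G$ are conjugate, and every element of finite order is conjugate into $H$;
\item for some $a,b\in\N$ there is an exact sequence of $\Z G$-modules
\[
0\to \Z G^{b}\to \Z G^{a}\to \Z[G/H]\to\Z\to 0;
\]
\item for all $R$ and $n$, the group $G$ is of type $\FP_n(R)$ (resp.\ $\FP(R)$) if and only if $H$ is, and $\cd_R G=\max\{2,\cd_R H\}$.
\end{enumerate}
\end{theorem}

For $H=1$ this gives an infinite group of type $\FP$ and cohomological dimension $2$ with two conjugacy classes.

\begin{remark}
In \cite[Theorem 1.4]{LSW}, a simple overgroup with the finiteness properties of $H$ is obtained when $H$ is linear over $\Q$. Theorem~\ref{intro:main} needs no such assumption, and it controls conjugacy, torsion and dimension. On the other hand, it does not transfer finite presentability, and we do not claim that $H$ is a quasi-retract of $G$. For finitely generated groups with solvable word problem, Question~\ref{q:LSW} is also answered by the recent embedding into simple groups of type $\F_\infty$~\cite{OAIsimple}.
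\end{remark}

As in~\cite{Osin}, the group $G$ is a direct limit of small cancellation quotients, and conjugacy is achieved by forming an HNN extension and then eliminating the stable letter. The difficulty is that every such step adds a generator to the relation module. To remove a generator $\rho$ again, we let it bound a surface of large genus and kill the fundamental group of this surface. This creates further generators, which are removed at later stages. In the limit the kernel is acyclic, and finiteness properties pass to the quotient.

For this to work, the surfaces must satisfy a small cancellation condition in a group that has already acquired many relations. We therefore install in advance, for every possible word $\rho$, infinitely many surfaces whose edges carry pairwise different labels. This takes infinitely many relations, but they fall into only three families. Sapir's aspherical version of Higman's embedding theorem~\cite{Sapir} allows us to absorb the three families in the vertex groups of a negatively curved triangle of groups (Section~\ref{sec:triangle}). The distinct labels make the surfaces rigid, and we show in Section~\ref{sec:admissible} that all but finitely many of them stay rigid at each stage. The limit is taken in Section~\ref{sec:kernel}.

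Several ingredients have precedents. Acyclic kernels appear in Howie's account of Bestvina--Brady groups~\cite{Howie} and in Leary's work~\cite{LearyFP}. Brown and Leary~\cite{BL} construct groups of type $\FP$ by embedding subgroups that carry infinitely many small cancellation relations in groups of type $\F$. Fournier-Facio and Sun~\cite{FFS} control the cohomology of limits of small cancellation quotients through the Cohen--Lyndon property, as we do here.

Our groups always contain free subgroups and are never finitely presented, so the method does not reach the following two questions.

\begin{question}
Does every countable torsion group embed in a simple torsion group of type $\FP_\infty$?
\end{question}

\begin{question}
Does every finitely generated torsion-free group with solvable word problem embed in a group of type $\F_\infty$ with two conjugacy classes?
\end{question}

\section{Background on small cancellation}

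\subsection{Hyperbolic spaces}
All actions are by isometries. A length space with a group action is equivariantly quasi-isometric to a graph, and we pass to such a graph whenever convenient. We use the following standard facts about a hyperbolic space $X$; see \cite[Chapter III.H]{BH} and \cite{Coulon14}, and \cite[Proposition 2.6]{KR} for the last one. A bound is \emph{uniform} if it depends only on the hyperbolicity constant and on the other constants in the statement.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} Quasi-geodesics are uniformly close to geodesics. A path that is a quasi-geodesic on all subintervals of a sufficiently large length is a uniform quasi-geodesic. So is a chain of quasi-geodesics with bounded gaps and bounded Gromov products at the junctions, if all pieces other than the first and the last are sufficiently long.
\item\label{H2} Nearest point projection to a quasiconvex set $Z$ increases distances by at most a uniform additive constant. If $Z'$ is also quasiconvex, the diameter of its projection to $Z$ is called the \emph{overlap} of $Z'$ with $Z$. Up to a uniform additive error, it is the supremum of the lengths of geodesics that lie uniformly close to both sets. In particular it is symmetric up to such an error.
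\item\label{H3} If an isometry moves two points by at most $r$, then it moves every point on a geodesic between them by at most $r$ plus a uniform constant.
\item\label{H4} Coning off a family of uniformly quasiconvex subsets of a hyperbolic graph gives a hyperbolic graph.
\end{enumerate}

\subsection{The small cancellation theorem}
We use the geometric small cancellation theory of Delzant and Gromov~\cite{DG} in the following form; see \cite[Sections 4--6]{Coulon14}, \cite{Coulon16} and \cite[Chapter 5]{DGO}. No properness or acylindricity is assumed. We write $\lambda X$ for $X$ with the metric $d_X$ multiplied by $\lambda$.

\begin{theorem}\label{thm:sc}
There is a universal constant $\delta_1$ such that, for all $\delta,\kappa\geq0$, all $r_0\geq 1$ and all sufficiently small $\lambda>0$, there is a number $T$ with the following property. Let $G$ act on a $\delta$-hyperbolic graph $X$, let $1\neq\Lambda\leq G$, and let $Z\subseteq X$ be a non-empty, $\Lambda$-invariant, $\kappa$-quasiconvex set. Suppose that
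\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} $gZ$ has overlap at most $\kappa$ with $Z$ for all $g\in G\setminus\Lambda$;
\item\label{S2} every non-trivial element of $\Lambda$ moves every point of $Z$ by at least $T$.
\end{enumerate}
Let $K$ be the normal closure of $\Lambda$ in $G$. Then the following hold.
\begin{enumerate}
\item $K$ is the free product of the groups $g\Lambda g^{-1}$, where $g$ runs through some transversal of $K$ in $G$.
\item Every element of finite order in $G/K$ is the image of an element of finite order.
\item There is a $G$-space $(\dot X,\dot d)$, obtained from $\lambda X$ by attaching a cone along a neighbourhood of each translate of $Z$, such that $\bar X=\dot X/K$ is a $\delta_1$-hyperbolic length space. The radius of these neighbourhoods in $X$ depends only on $\delta$ and $\kappa$.
\item For $x\in X$, the $r_0$-ball about $x$ in $\dot X$ maps isometrically onto the $r_0$-ball about its image in $\bar X$, and $\dot d(x,kx)>r_0$ for $1\neq k\in K$.
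\item For $x,x'\in X$ we have $\dot d(x,x')\leq\lambda d_X(x,x')$. If $\dot d(x,x')\leq r_0$, then also $\lambda d_X(x,x')\leq\pi\sinh\dot d(x,x')$.
\end{enumerate}
\end{theorem}

To compare this with the sources, take hyperbolic cones of a large radius, at least $20r_0$. Rescaling by $\lambda$ makes the hyperbolicity constant and the overlaps as small as required there, and $T$ is chosen last. In (1), \cite[Theorem 5.3]{DGO} expresses $K$ as a free product of conjugates of $\Lambda$. No $K$-conjugacy class occurs twice among the factors. None is omitted either,because the remaining classes generate a group that acts freely on the apices of the omitted class.

\section{A triangle of groups with many surfaces}\label{sec:triangle}

\subsection{Labelled surfaces}
Indices $i$ are read modulo $3$. Let $\hat D_i$ be the free group on $a_i,b_i$, and let $D_i$ be the subgroup freely generated by the \emph{letters} $b_i^{-k}a_ib_i^{k}$, $k\geq 0$. We call $k$ the index of the letter. A \emph{marking} is a tuple $\alpha=(\alpha_1,\ldots,\alpha_{3m})$ with $m\geq 2$ and $\alpha_j\in D_j$. Every element of $D_1*D_2*D_3$ is the product of the entries of some marking. Fix a computable sequence of markings $\alpha^{(1)},\alpha^{(2)},\ldots$ in which each marking occurs infinitely often.

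Let $\Delta\subset\HH^2$ be the equilateral triangle with angles $\pi/4$, let $d$ be its diameter, and put $\ell_n=100dn$. Colour its sides by $1,2,3$. The corner between the sides $i$ and $i+1$ has \emph{type} $i$. Reflections in the sides produce a tiling of $\HH^2$ with coloured sides, typed vertices and eight triangles at each vertex. The triangles are alternately \emph{positive} and \emph{negative}.

Let $n\geq1$, and let $3m$ be the length of $\alpha=\alpha^{(n)}$. Since the reflection group is residually finite, the tiling descends to a closed oriented hyperbolic surface with systole at least $3\ell_n$. Pick two positive triangles whose centres are at distance at least $\ell_n$. Let $S_n$ be an $m$-fold cyclic cover that is totally branched over these two centres and unbranched elsewhere. The lower bounds on distances can be certified using word length in the reflection group, so $S_n$ can be found by an effective search.

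The surface $S_n$ is tiled by \emph{cells}. Two of them contain the branch points and have $3m$ sides; we call them \emph{special}. The others are copies of $\Delta$. The universal cover $\widetilde S_n$ is CAT$(-1)$, and
\begin{equation}\label{eq:large}
\parbox{0.82\linewidth}{distinct branch points of $\widetilde S_n$ are at distance at least $\ell_n$, and non-trivial deck transformations move every point by at least $\ell_n$.}
\end{equation}
Indeed, a geodesic in $S_n$ between successive branch points projects to a geodesic arc or loop with ends at the chosen centres, and a closed geodesic avoiding the branch points projects to a closed geodesic.

Proceeding by induction on $n$, label each side $e$ of colour $i$ in $S_n$ by a letter $z_e\in D_i$. We do this computably, \emph{never using a letter twice}, and using only indices that exceed $n$ and all indices occurring in $\alpha^{(n)}$. Orient the edges of the dual graph from positive to negative cells, and give the edge crossing $e$ the label $z_e$. Choose one special cell and list its sides in cyclic order as $e_1,\ldots,e_{3m}$, where $e_j$ has colour $j$. Replace the dual vertex in this cell by a cycle $x_1,\ldots,x_{3m}$ around the branch point. The edge crossing $e_j$ now starts at $x_j$, and the edge from $x_j$ to $x_{j+1}$ is labelled $\alpha_j$. Call the resulting labelled graph $\Theta_n\subset S_n$.

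The complement of $\Theta_n$ consists of a \emph{central disc}, with boundary label $\alpha_1\cdots\alpha_{3m}$, and one disc around each vertex of the tiling. The boundary label of the disc around a vertex of type $i$ is a word in $D_i*D_{i+1}$, which we call a \emph{vertex word of type $i$}.

\subsection{The group $A$}
Let $V_i$ be the quotient of $D_i*D_{i+1}$ by all vertex words of type $i$ in all the surfaces $S_n$.

Each side of colour $i$ or $i+1$ has exactly one endpoint of type $i$, so its label is contributed exactly once to these words. An entry $\alpha_j$ of a marking occurs in them only for $j\equiv i$, and then as part of the syllable $(\alpha_j^{-1}z_{e_j})^{\pm1}$. Replacing all these letters $z_{e_j}$ by $\alpha_j^{-1}z_{e_j}$ gives a new basis of $D_i$, because $\alpha_j$ involves only letters of smaller index than $z_{e_j}$. In the new basis, each relator is a product of eight distinct basis elements or their inverses, taken alternately from $D_i$ and $D_{i+1}$, and no two relators share a basis element.

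It follows that the presentation complex of $V_i$ is homotopy equivalent to a graph. It also follows that the Cayley graph of $V_i$ is a tree-like union of single edges and relator octagons, joined at cut vertices. A non-empty reduced word representing $1$ therefore runs around a whole octagon and has at least eight syllables. In particular, $D_i$ and $D_{i+1}$ embed in $V_i$ and intersect trivially. Put
\[
\hat V_i=\hat D_i*_{D_i}V_i*_{D_{i+1}}\hat D_{i+1}.
\]
The corresponding graph of aspherical spaces is aspherical. Collapsing its two mapping cylinders gives the complex of the presentation of $\hat V_i$ with generators $a_i,b_i,a_{i+1},b_{i+1}$ and the vertex words as relators. This presentation is recursive, since the words coming from $S_n$ are computable and have length at least $n$. So we can apply the following result.

\begin{theorem}[Sapir {\cite[Theorem 1.1]{Sapir}}]
A finitely generated group with an aspherical recursive presentation complex embeds in a group with a finite aspherical presentation complex.
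\end{theorem}

Let $W_i\geq\hat V_i$ be such a group. Its \emph{coset graph} $\mathcal L_i$ has one edge for each $w\in W_i$, joining the vertices $w\hat D_i$ and $w\hat D_{i+1}$. The eight group elements on a translate of a relator octagon form the edges of a cycle in $\mathcal L_i$, which we again call an \emph{octagon}.

\begin{lemma}\label{lem:link}
The graph $\mathcal L_i$ has girth $8$, and the intersection of two distinct octagons is contained in a closed edge.
\end{lemma}
\begin{proof}
Each component of $\mathcal L_i$ is a copy of the coset graph of $\hat V_i$. By Bass--Serre theory, this is a tree of copies of the coset graph of $(V_i;D_i,D_{i+1})$ joined at cut vertices. So it suffices to treat the last graph. A cycle of length $k$ in it gives a reduced word with $k$ syllables that represents $1$, hence $k\geq8$. If $C\neq C'$ are octagons in the Cayley graph of $V_i$, there is a vertex $x\in C$ that lies on every path from $C$ to $C'$. Cosets of $D_i$ and $D_{i+1}$ span connected subgraphs, so only $xD_i$ and $xD_{i+1}$ can meet both $C$ and $C'$.
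\end{proof}

Consider the triangle of groups over $\Delta$ with trivial face group, edge groups $\hat D_i$ and vertex groups $W_i$. Its vertex links are the graphs $\mathcal L_i$ with edges of length $\pi/4$. By Lemma~\ref{lem:link} and the theorem of Gersten and Stallings \cite{Stallings}, see \cite[II.12.28]{BH}, the local groups embed in the colimit $A$, and $A$ acts on a CAT$(-1)$ complex $Y$ with fundamental domain $\Delta$ and the given stabilizers. The stabilizer of a $k$-cell has a finite classifying space of dimension at most $2-k$. Hence $A$ has a finite $2$-dimensional classifying space \cite[Section 6.1]{Geo}. In particular it is torsion-free.

\subsection{Tracks}
Let $S_n^\circ$ be the complement in $S_n$ of the two closed special cells. Given a homomorphism $A\to G$, we define a principal $G$-bundle
\[
E(G)\to\bigsqcup_n S_n^\circ
\]
as follows. Take a copy $(g,\tau)$ of each non-special cell $\tau$ for each $g\in G$. If $e$ is a common side of a positive cell $\tau$ and a negative cell $\tau'$, glue $(g,\tau)$ to $(gz_e,\tau')$ along $e$. Over $S_n^\circ$ this gives a covering space because the vertex words are trivial in $A$. We give it the lifted path metric.

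\begin{definition}
A \emph{track of level $n$} is a path in $E(G)$ that projects to a locally geodesic segment in $S_n$ staying at distance at least $10d$ from the branch points. Two tracks \emph{touch} if they can be joined by a path of length at most $2d$ in $E(G)$.
\end{definition}

Tracks of different levels never touch. The next lemma says that the same holds for translates of a short track.

\begin{lemma}\label{lem:short}
If a track $\gamma$ of level $n$ and length at most $\ell_n/2$ touches $g\gamma$, then $g=1$.
\end{lemma}
\begin{proof}
Join $\gamma(s)$ to $g\gamma(s')$ by a path of length at most $2d$. Together with $\gamma|_{[s,s']}$, it projects to a loop in $S_n$ of length less than $\ell_n$. By~\eqref{eq:large} this loop lifts to a loop in $\widetilde S_n$, so $|s-s'|\leq 2d$. The loop thus lies in a ball of radius $4d$ that is a disc in $S_n^\circ$, and its holonomy $g$ is trivial.
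\end{proof}

Sending $(g,\tau)$ to $g\Delta$ defines an equivariant map $E(A)\to Y$.

\begin{lemma}\label{lem:rigid}
Tracks in $E(A)$ map to geodesics in $Y$. There is a bound on the overlap of the images of any two tracks that do not touch.
\end{lemma}
\begin{proof}
Adjacent cells map to distinct triangles. The link of a vertex maps to an octagon, which is isometrically embedded by Lemma~\ref{lem:link}. Hence local geodesics map to local geodesics, and these are geodesics in $Y$. For the same reason, the $3d$-neighbourhood of a track, developed as a convex subset of $\HH^2$, embeds isometrically in $Y$. Call its image the \emph{strip} of the track.

Suppose that two tracks have very large overlap. Since $Y$ is CAT$(-1)$, their images have long subsegments that are as close as we wish. There is a positive lower bound on the distance between disjoint closed triangles of $Y$. So the two strips have two common points that are far apart and within distance $d$ of both tracks. By convexity, the geodesic $\sigma$ between these points lies in both strips and within distance $d$ of both tracks.

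We claim that the strips share two adjacent triangles $g\Delta$ and $g'\Delta$ that meet $\sigma$. If $\sigma$ has no vertex of $Y$ in its interior, then it crosses an edge transversally and the claim is clear. Otherwise the links of the two strips at such a vertex are octagons with two common points at distance $\pi$. They coincide by Lemma~\ref{lem:link}, which again gives the claim.

In each strip, $g\Delta$ is the image of a cell $(g,\tau)$, and $g^{-1}g'=z_e^{\pm1}$, where $e$ is a side of $\tau$ and the exponent is the sign of $\tau$. Since no label is used twice, $g^{-1}g'$ determines $e$ and $\tau$. A point of $\sigma\cap g\Delta$ therefore comes from the same point of $E(A)$ for both strips, and the tracks touch.
\end{proof}

\section{Creating conjugacy in admissible groups}\label{sec:admissible}

From now on we fix a finitely generated group $H$ and put $H^+=H*\langle t\rangle$, where $t$ has infinite order.

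\subsection{Admissible groups}
Suppose that a group $G$ receives a homomorphism from $A$ and acts on a space $X$ with base point $o$. Choose an equivariant map $p\colon E(G)\to X$ that sends each point to $go$, where $(g,\tau)$ is some closed cell containing the point.

\begin{definition}
A group $G$ with a homomorphism $A*H^+\to G$ is \emph{admissible} if $H^+$ embeds in $G$, every element of finite order is conjugate into $H$, and $G$ acts on a hyperbolic graph $X$ so that the following hold for some $n_0$:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $H^+$, $D_1$, $D_2$ and $D_3$ have bounded orbits;
\item\label{A2} $p$ maps all tracks of level at least $n_0$ to quasi-geodesics with the same constants;
\item\label{A3} there is a common bound on the overlap of $p(\gamma)$ with $p(\gamma')$ for all tracks $\gamma,\gamma'$ of level at least $n_0$ that do not touch.
\end{enumerate}
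\end{definition}

These conditions do not depend on $o$ or $p$, and they are preserved by equivariant quasi-isometries. The group $A*H^+$ is admissible. Indeed, it acts on a tree of copies of $Y$ joined at cut points, with $H^+$ fixing a point. Each track maps into a single copy of $Y$, and tracks in different copies have bounded overlap. For tracks in the same copy, Lemma~\ref{lem:rigid} applies.

\begin{lemma}\label{lem:hnn}
If $G$ is admissible and $g\in G$ has infinite order, then the HNN extension $G'=\langle G,y\mid y^{-1}gy=t\rangle$ is admissible.
\end{lemma}
\begin{proof}
We first arrange that $g$ fixes a point. Let $Z$ be the union of all geodesics between points of $\langle g\rangle o$. It is quasiconvex, and $g$ moves its points a bounded distance by~\ref{H3}.

We claim that there is a bound on the overlap of any translate $kZ$ with any track of sufficiently high level. Fix a large number $s$. If the overlap is large enough, the track has a subtrack $\gamma$ of length $s$ such that $p(\gamma)$ is uniformly close to $kZ$. Then $kgk^{-1}$ moves $p(\gamma)$ a distance that is bounded independently of $s$. If $s$ was chosen large enough, $\gamma$ touches $kgk^{-1}\gamma$ by~\ref{A3}. This contradicts Lemma~\ref{lem:short} at all levels $n$ with $\ell_n\geq 2s$, and the claim follows.

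Cone off the translates of $Z$ and of the bounded set $\langle t\rangle o$. The resulting graph $X_1$ is hyperbolic by~\ref{H4}, and $g$ and $t$ fix vertices $v_g$ and $v_t$. Let $\gamma$ be a track of sufficiently high level. By the claim, the projection of $X$ to $p(\gamma)$ is coarsely Lipschitz from the metric of $X_1$ to that of $X$, with constants independent of $\gamma$. This gives~\ref{A2} for $X_1$. If two such tracks $\gamma,\gamma'$ have large overlap in $X_1$, then two points of $p(\gamma')$ are $X_1$-close to two distant points of $p(\gamma)$. Applying the projection shows that the overlap in $X$ is large too. So~\ref{A3} holds for $X_1$.

Now take one copy of $X_1$ for each coset of $G$ in $G'$, and join $kv_g$ to $kyv_t$ by an edge for each coset $k\langle g\rangle$. The result is a tree of copies of $X_1$, modelled on the Bass--Serre tree, on which $G'$ acts. It is hyperbolic, and \ref{A1}--\ref{A3} follow as for $A*H^+$. Finally, $G$ embeds in $G'$, and every element of finite order in $G'$ is conjugate into $G$.
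\end{proof}

\subsection{Admissible quotients}
The next result is the reason why unused surfaces remain available throughout the construction.

\begin{proposition}\label{prop:quotient}
Let $G$ be admissible, with a fixed action on $X$, and let $\kappa\geq0$. There is a number $T$ with the following property. Let $1\neq\Lambda\leq G$ preserve a non-empty $\kappa$-quasiconvex set $Z$ satisfying \textup{\ref{S1}}, \textup{\ref{S2}} and
\begin{enumerate}[label=\textup{(S3)}]
\item\label{S3} $p(\gamma)$ has overlap at most $\kappa$ with $Z$ for all tracks $\gamma$ of sufficiently high level.
\end{enumerate}
Then the normal closure $K$ of $\Lambda$ satisfies the conclusions of Theorem~\ref{thm:sc}, and $G/K$ is admissible.
\end{proposition}
\begin{proof}
We only consider tracks whose level is high enough for \ref{A2}, \ref{A3} and \ref{S3}. This family is $G$-invariant. For such a track $\gamma$, let $c_\gamma$ be a geodesic joining the ends of $p(\gamma)$, and let $\pr\colon X\to c_\gamma$ be the nearest point projection. There is a constant $\kappa_1$, depending only on the action and on $\kappa$, that bounds all of the following:
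\begin{itemize}
\item the additive error of $\pr$ in~\ref{H2}, and the diameter of $H^+o$;
\item the diameter of the image under $\pr$ of the base of any cone in Theorem~\ref{thm:sc}(3);
\item the overlap of $c_{\gamma'}$ with $c_\gamma$ when $\gamma$ and $\gamma'$ do not touch.
\end{itemize}
Apply Theorem~\ref{thm:sc} with a small $\lambda<1/\kappa_1$ and with a universal constant $r_0$ that will be specified in the course of the proof. This determines $T$. By parts (2) and (4) of that theorem, elements of finite order in $G/K$ are conjugate into $H$, and $H^+\cap K=1$. Condition~\ref{A1} passes to $\bar X$.

A path of length $s$ in $\dot X$ between points of $X$ can be cut at points of $X$ into at most $2s+2$ pieces, each of which has length at most $1$ or lies in a single cone. By Theorem~\ref{thm:sc}(5), the projections of the ends of a piece are at distance at most $\pi\sinh 1+1<5$ in $\lambda X$. Hence
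\[
\lambda d_X(\pr x,\pr x')\leq 10\,\dot d(x,x')+10\qquad(x,x'\in X).
\]
So $c_\gamma$, parametrized by length in $\lambda X$, is a quasi-geodesic in $\dot X$ with universal constants. Choose $r_0$ large compared with $\delta_1$. By Theorem~\ref{thm:sc}(4) and~\ref{H1}, the image $\bar c_\gamma$ in $\bar X$ is then also a quasi-geodesic with universal constants. Since every track in $E(G/K)$ lifts to $E(G)$, this proves~\ref{A2}.

For~\ref{A3}, let $r$ be a universal constant such that two of the paths $\bar c_\gamma$ with large overlap are $r$-close along long subsegments, and put $M=2\pi\sinh r+3$. If the overlap of $\bar c_{\gamma'}$ with $\bar c_\gamma$ is large enough, there are points $x_1,x_2\in c_\gamma$ with $\lambda d_X(x_1,x_2)=M$, and points $x_1',x_2'\in c_{\gamma'}$ such that $x_j$ and $x_j'$ are $r$-close in $\bar X$. The distance $\lambda d_X(x_1',x_2')$ is universally bounded.

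Translate $\gamma'$ by an element of $K$ so that $\dot d(x_1,x_1')\leq r$. If $r_0$ is large enough, all four points lie in the $r_0$-ball about $x_1$, so $\dot d(x_2,x_2')\leq r$ as well. Thus $\lambda d_X(x_j,x_j')\leq\pi\sinh r$ for $j=1,2$, and
\[
\lambda d_X(\pr x_1',\pr x_2')\geq M-2\pi\sinh r-2=1>\lambda\kappa_1 .
\]
Therefore $\gamma$ and $\gamma'$ touch in $E(G)$, and so do their images in $E(G/K)$.
\end{proof}

By Theorem~\ref{thm:sc}(1), in the situation of Proposition~\ref{prop:quotient} we have isomorphisms of $G/K$-modules
\begin{equation}\label{eq:CL}
H_j(K)\cong\Z[G/K]\otimes H_j(\Lambda)\qquad(j\geq1).
\end{equation}

\subsection{Attaching a single cell}
We write $BG$ for a classifying space of $G$.

\begin{lemma}\label{lem:generator}
Let $G$ be admissible and $s\in G$. There is an element $u$ of the subgroup generated by the images of $D_1,D_2,D_3$ such that $\bar G=G/\langle\!\langle us^{-1}\rangle\!\rangle$ is admissible, and attaching a $2$-cell to $BG$ along $us^{-1}$ gives a model for $B\bar G$.
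\end{lemma}
\begin{proof}
Let $n$ be large. By~\eqref{eq:large}, a geodesic leaving a branch point of $S_n$ provides a track $\gamma$ of level $n$ and length $\ell_n/4$. After a translation, $p(\gamma)$ runs from $o$ to $uo$, where $u$ is a product of labels and their inverses. Put $w=us^{-1}$, $\Lambda=\langle w\rangle$ and $Z=\Lambda p(\gamma)$. By~\ref{A2} we have $w\neq1$ for large $n$. All bounds in the rest of the proof are independent of $n$.

The paths $w^jp(\gamma)$ form a chain with gaps of length $d_X(o,so)$. By Lemma~\ref{lem:short} and~\ref{A3}, consecutive paths have bounded overlap, so the Gromov products at the junctions are bounded. By~\ref{H1}, the chain is a uniform quasi-geodesic. Thus $Z$ is uniformly quasiconvex, $\Lambda$ is infinite cyclic, and~\ref{S2} holds for any given $T$ once $n$ is large.

If $gZ$ has sufficiently large overlap with $Z$, then $gw^j\gamma$ touches $w^k\gamma$ for some $j,k$ by~\ref{A3}. Lemma~\ref{lem:short} gives $g\in\Lambda$, which proves~\ref{S1}. Condition~\ref{S3} follows in the same way, because tracks of level greater than $n$ touch no translate of $\gamma$. So Proposition~\ref{prop:quotient} applies.

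Let $K$ be the kernel of $G\to\bar G$. The universal cover of $BG\cup e^2$ is obtained from $BK$ by attaching a free $\bar G$-orbit of $2$-cells. By~\eqref{eq:CL}, their boundaries form a basis of $H_1(K)$, and $H_j(K)=0$ for $j\geq2$. The universal cover is therefore acyclic, hence contractible.
\end{proof}

\begin{corollary}\label{cor:conjugate}
Let $G$ be admissible and let $g\in G$ have infinite order. There is an admissible quotient $G/K$ in which $g$ is conjugate to $t$, such that $H_1(K)\cong\Z[G/K]$ and $H_j(K)=0$ for $j\geq2$.
\end{corollary}
\begin{proof}
Form $G'$ as in Lemma~\ref{lem:hnn}. A model for $BG'$ is obtained from $BG$ by attaching a $1$-cell $y$ and one $2$-cell. Apply Lemma~\ref{lem:generator} to $G'$ and $s=y$. Since $u\in G$, the new $2$-cell cancels the $1$-cell $y$. The resulting admissible group is thus a quotient $G/K$ with a classifying space of the form $BG\cup e^2$. The homology of $K$ is read off from the long exact sequence of its universal cover relative to $BK$.
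\end{proof}

\section{Making the kernel acyclic}\label{sec:kernel}

\subsection{Killing a surface group}
Let $G$ be admissible, and let $\alpha$ be a marking whose product $\alpha_1\cdots\alpha_{3m}$ is trivial in $G$. If $\alpha^{(n)}=\alpha$, then every complementary disc of $\Theta_n$ has trivial boundary label in $G$. The labels therefore define a homomorphism $\theta_n\colon\pi_1(S_n,x_1)\to G$.

\begin{lemma}\label{lem:surface}
For all sufficiently large $n$ with $\alpha^{(n)}=\alpha$, the map $\theta_n$ is injective and Proposition~\ref{prop:quotient} applies to its image $\Lambda$.
\end{lemma}
\begin{proof}
In this proof, bounds may depend on $G$ and $\alpha$ but not on $n$. Reading labels gives a $\theta_n$-equivariant map to $G$ from the vertices of the preimage of $\Theta_n$ in $\widetilde S_n$. It induces an equivariant map $q\colon\widetilde S_n\to X$, which sends a point to $go$, where $g$ is the value at a vertex in the same cell. By~\ref{A1}, $q$ is uniformly coarsely Lipschitz. Outside the special cells we may take $q=p\circ\hat q$, where $\hat q$ is an equivariant map to $E(G)$ covering the identity of $S_n^\circ$.

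Consider a geodesic in $\widetilde S_n$, and remove its intersections with the open $10d$-balls about the branch points. The removed segments, which we call gaps, have length at most $20d$. The remaining pieces are mapped by $\hat q$ to tracks. By~\eqref{eq:large}, all pieces but the first and last have length at least $\ell_n-20d$.

We claim that the Gromov products in $X$ at the gaps are bounded. Otherwise, by~\ref{A2} and~\ref{A3}, two subtracks on opposite sides of a gap touch, and we can choose them at distance between $3d$ and $C$ from the gap, with $C$ independent of $n$. So there are points $x,x'$ on the geodesic, at distance between $6d$ and $2C+20d$, such that $\hat q(x)$ and $\hat q(x')$ are joined by a path of length at most $2d$. Project this path to $S_n$ and lift it to $\widetilde S_n$ starting at $x$. It ends at $hx'$ for a deck transformation $h$. Then $h\neq1$ and $h$ moves $x'$ by at most $2C+22d$. For large $n$ this contradicts~\eqref{eq:large}.

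By~\ref{H1}, $q$ is a uniform quasi-isometric embedding. Hence $Z=q(\widetilde S_n)$ is uniformly quasiconvex. By~\eqref{eq:large}, for large $n$ the map $\theta_n$ is injective and~\ref{S2} holds for any given $T$.

Suppose that $gZ$ has large overlap with $Z$. Then there are geodesics $\sigma,\sigma'$ in $\widetilde S_n$ of large but bounded length such that $q(\sigma)$ and $gq(\sigma')$ are uniformly close. For large $n$, each of them meets at most one gap. Passing to subsegments and using~\ref{A3}, we find points $x,x'$ such that $\hat q(x)$ and $g\hat q(x')$ are joined by a path in $E(G)$. Lifting its projection as before gives a deck transformation $h$ with $\hat q(hx')=g\hat q(x')$. Since $G$ acts freely on $E(G)$, we get $g=\theta_n(h)\in\Lambda$. This proves~\ref{S1}. The same argument shows that a track of level at least $n_0$ that has large overlap with $Z$ touches a track of level $n$, which proves~\ref{S3}.
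\end{proof}

\subsection{The limit}
Apply Lemma~\ref{lem:generator} successively to the elements of a finite generating set of $A*H^+$. We obtain a finitely generated admissible group $\Gamma$ such that
\begin{equation}\label{eq:Gamma}
\parbox{0.82\linewidth}{$\Gamma$ is generated by the images of $D_1,D_2,D_3$, and a model for $B\Gamma$ is obtained from $BH$ by attaching finitely many cells of dimensions $1$ and $2$.}
\end{equation}

\begin{proposition}\label{prop:limit}
There is a normal subgroup $N\trianglelefteq\Gamma$ with the following properties:
\begin{enumerate}
\item $N$ is the union of a strictly increasing sequence of normal subgroups $N_k$ such that every $\Gamma/N_k$ is admissible;
\item every element of infinite order in $\Gamma/N$ is conjugate to $t$;
\item $H_j(N)=0$ for all $j\geq1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Starting from $N_0=1$, we construct the groups $N_k$ so that $G_k=\Gamma/N_k$ is admissible, $H_j(N_k)=0$ for $j\geq2$, and $H_1(N_k)$ is a free $\Z G_k$-module with a chosen finite ordered basis.

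Suppose that $N_k$ is given and that $G_{k+1}=G_k/K$, where $H_j(K)=0$ for $j\geq3$. Consider the Lyndon--Hochschild--Serre spectral sequence of
\[
1\to N_k\to N_{k+1}\to K\to1 .
\]
Since $H_1(N_k)$ is free over $\Z K$, the only possibly non-zero term of the second page outside the bottom row is $H_1(N_k)_K$. Hence $H_j(N_{k+1})=0$ for $j\geq 3$, and there is an exact sequence of $\Z G_{k+1}$-modules
\begin{equation}\label{eq:five}
0\to H_2(N_{k+1})\to H_2(K)\xrightarrow{\ \partial\ }H_1(N_k)_K\to H_1(N_{k+1})\to H_1(K)\to0 .
\end{equation}
The module $H_1(N_k)_K$ is free on the chosen basis. We use two kinds of steps.

\smallskip
\emph{Conjugation step.} Given $g\in G_k$ of infinite order, take $K$ from Corollary~\ref{cor:conjugate}. By~\eqref{eq:five}, $H_2(N_{k+1})=0$, and $H_1(N_{k+1})$ is free on the image of the old basis and one new element.

\smallskip
\emph{Surface step.} Represent the first basis element of $H_1(N_k)$ by $\rho\in N_k$. By~\eqref{eq:Gamma}, there is a marking $\alpha$ whose product in $\Gamma$ is $\rho$. Choose $n$ as in Lemma~\ref{lem:surface} for $G_k$ and $\alpha$, and let $K$ be the normal closure of the image of $\theta_n$. By~\eqref{eq:CL}, $H_1(K)$ is free of finite positive rank, $H_2(K)$ is free on the fundamental class $[S_n]$, and the higher homology of $K$ vanishes.

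The vertex words are already trivial in $\Gamma$. Hence, after removing the central disc from $S_n$, the labels define a homomorphism from the fundamental group to $\Gamma$. It lifts $\theta_n$, so its image lies in $N_{k+1}$, and it sends the boundary curve to $\rho$. By the usual description of the transgression, $\partial[S_n]=\pm[\rho]$. Thus $\partial$ is injective, and its image is the summand generated by the first basis element. By~\eqref{eq:five}, $H_2(N_{k+1})=0$, the class $[\rho]$ vanishes in $H_1(N_{k+1})$, and this module is free on the images of the other old basis elements together with finitely many new ones.

\smallskip
In both steps, put the new basis elements after the old ones. Enumerate $\Gamma$, beginning with $t$. For each element in turn, perform a conjugation step if its current image has infinite order, and then perform a surface step. The basis is non-empty after the first step, and $K\neq1$ at every step. This gives (1).

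An element that has infinite order in $\Gamma/N$ has infinite order in every $G_k$, which gives (2). Every basis element is killed after finitely many surface steps, so the direct limit of the modules $H_1(N_k)$ is zero. Since homology commutes with direct limits, (3) follows.
\end{proof}

\section{Torsion-free overgroups of type $\FP_\infty$}

For Theorem~\ref{intro:embedding} we need a torsion-free version of the embedding theorem of Bartholdi and Mikhailov. We derive it from the following facts, proved in \cite[Sections 3--6]{BM}. To a finitely generated group $B$ they associate a finitely generated group $\mathcal K(B)$ and an embedding $\iota\colon B\to\mathcal K(B)$ such that:
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} a presentation of $\mathcal K(B)$ is obtained from finitely many copies of a presentation of $B$ by adding finitely many explicit relators;
\item\label{K2} $\mathcal K(B)$ is the fundamental group of a finite non-positively curved complex of groups with local groups $1$, $B$ and $B\times B$;
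\item\label{K3} if $B$ is of type $\FP_m$, where $m\geq1$, and $f\colon\mathcal K(B)\to B$ is an embedding, then the ascending HNN extension of $B$ along $f\iota$ is of type $\FP_{m+1}$.
\end{enumerate}
By~\ref{K2} and the fixed point theorem for finite groups acting on complete CAT$(0)$ spaces, $\mathcal K(B)$ is torsion-free whenever $B$ is. The device of factoring an endomorphism through a better behaved group, which we use below, appears in \cite{FFZ,OAIuniv}.

\begin{proposition}\label{prop:tf}
Every countable torsion-free group embeds in a torsion-free group of type $\FP_\infty$.
\end{proposition}
\begin{proof}
Fix an oracle that enumerates a presentation of the given group. Call a presentation on countably many generators \emph{enumerable} if a machine with this oracle enumerates it. Closing the relators under consequences and roots turns an enumerable presentation, uniformly in the machine, into one of the largest torsion-free quotient; compare~\cite{Chiodo}. Take the free product of all these quotients and embed it in a two-generator group $B$ by the explicit construction of~\cite{HNN}, which creates no torsion. Then $B$ is torsion-free and has an enumerable presentation. Moreover, from a machine that presents a torsion-free group one can compute an embedding of that group in $B$. In particular $B$ contains the given group.

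Put $B_1=B$. Given a torsion-free group $B_m\geq B$ of type $\FP_m$ with an enumerable presentation, let $B_{m+1}$ be its ascending HNN extension along
\[
B_m\xrightarrow{\ \iota\ }\mathcal K(B_m)\hookrightarrow B\leq B_m .
\]
It is torsion-free, and it is of type $\FP_{m+1}$ by~\ref{K3}. By~\ref{K1}, the presentations of the groups $B_m$ are enumerable uniformly in $m$. Write $j_m\colon B\to B_m$ for the inclusion.

Let $P$ be the free product of all the groups $\mathcal K(B_m)$, amalgamated along the copies $\iota j_m(B)$ of $B$. It is torsion-free and has an enumerable presentation, so there is an embedding $f\colon P\to B$. Put $\beta_m=f\iota\colon B_m\to B$. The injective endomorphism $\varphi=\beta_mj_m$ of $B$ does not depend on $m$. Let $B^*$ be the ascending HNN extension of $B$ along $\varphi$. It is torsion-free and contains $B$.

The direct systems $(B,\beta_mj_m)$ and $(B_m,j_m\beta_m)$ have the same limit and induce the same automorphism of it. So $B^*$ is also the ascending HNN extension of $B_m$ along $j_mf\iota$. By~\ref{K3}, it is of type $\FP_{m+1}$ for every $m$.
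\end{proof}

\section{Applications}

It remains to deduce the statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{intro:main}]
Let $G=\Gamma/N$, with $N$ as in Proposition~\ref{prop:limit}. Since $\Gamma$ is finitely generated and $N$ is the union of a strictly increasing sequence of normal subgroups, $G$ is finitely generated but not finitely presented. Every $\Gamma/N_k$ is admissible, so $H^+$ embeds in $G$ and every element of finite order in $G$ is conjugate into $H$. Together with Proposition~\ref{prop:limit}(2), this proves (1).

For $1\neq h\in H$, the elements $ht$ and $ht^{-1}ht$ of $H^+$ have infinite order. Hence every non-trivial normal subgroup of $G$ contains an element of infinite order, and therefore contains all of them. Since $h=(ht)t^{-1}$, it contains the elements of finite order as well. Thus $G$ is simple.

For (2), take the model of $B\Gamma$ from~\eqref{eq:Gamma} and let $U$ be its cover with fundamental group $N$. It is acyclic by Proposition~\ref{prop:limit}(3). Since $N\cap H=1$, the preimage $U_H$ of $BH$ is a disjoint union of contractible spaces indexed by $G/H$. Therefore $H_2(U,U_H)=0$, and $H_1(U,U_H)$ is the kernel $I$ of the augmentation $\Z[G/H]\to\Z$. The cellular chain complex of the pair consists of two finitely generated free $\Z G$-modules, in degrees $1$ and $2$. This gives the exact sequence in (2).

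All terms of that sequence are free abelian, so it stays exact after tensoring with $R$. Hence in
\[
0\to R\otimes I\to R[G/H]\to R\to0
\]
the first module has a finite free resolution of length at most $1$. It follows that $R$ is of type $\FP_n$ over $RG$ if and only if $R[G/H]$ is; see \cite[Proposition 1.4]{Bieri}. Induction from $RH$ to $RG$ is faithfully flat, so this holds if and only if $H$ is of type $\FP_n(R)$.

The same sequence gives $\cd_RG\leq\max\{2,\cd_RH\}$. Conversely, $\cd_RG\geq\cd_RH$. Also $\cd_RG\geq2$, because a finitely generated group with $\cd_R\leq1$ is virtually free~\cite{Dunwoody}, whereas $G$ is infinite and simple. Finally, type $\FP(R)$ is equivalent to type $\FP_\infty(R)$ together with finiteness of $\cd_R$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:embedding}]
Embed the given group in a group $H$ of type $\FP_\infty$. In the torsion-free case use Proposition~\ref{prop:tf}, so that $H$ is torsion-free, and in the general case use~\cite{BM}. The group $G$ from Theorem~\ref{intro:main} is simple and of type $\FP_\infty$, and its elements of infinite order are conjugate. If $H$ is torsion-free, then so is $G$, and $G$ has exactly two conjugacy classes.
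\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:BB}]
The Bestvina--Brady group of $L$ is torsion-free, and it is finitely generated because $L$ is connected. It has the stated finiteness properties by the main theorem of~\cite{BB}. Apply Theorem~\ref{intro:main} to this group.
\end{proof}

\end{document}
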